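\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\begin{document}
\title{Hessian Elliptic Equations: Regularity in Two Complex Dimensions and Universality in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\tr{\mathop{\rm tr}}
\def\dv{\mathop{\rm div}}

\section{Introduction}

Our subject is the regularity of solutions of
$$F(D^2u)=0\leqno(1.1)$$
in a domain of $\R^n$. The operator $F$ is defined on the space $S^2(\R^n)$ of real symmetric matrices. It is always taken to be {\it uniformly elliptic}: for some constant $C_0$,
$$C_0^{-1}\|P\|\le F(M+P)-F(M)\le C_0\|P\|\quad\hbox{whenever } P\ge0.\leqno(1.2)$$
We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for Euclidean norms. Solutions of class $C^2$ are called {\it classical}.

Equation (1.1) is a {\it Hessian equation} when
$$F(M)=f(\lambda(M)),\leqno(1.3)$$
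where $\lambda(M)$ lists the eigenvalues of $M$ in increasing order. In $\C^n$ one may use the eigenvalues of the Hermitian matrix $(u_{i\bar j})$ instead. This gives the {\it complex Hessian equations}, which are equations (1.1) in $\R^{2n}$.

The Dirichlet problem for (1.1) in a ball, with continuous data, has exactly one viscosity solution, and this solution is locally $C^{1,\epsilon}$; see [CC], [CIL]. It is classical if $n=2$ [N], if $F$ is convex or concave [E], [K], or if $F$ is close enough to a linear operator [Cor]. Most other positive results keep some convexity [CY], [CaC], [Col], or treat a particular equation [Y]. Chu [Ch2] extends the planar theorem to higher dimensions under additional geometric hypotheses.

On the negative side, Nadirashvili and Vl\u adu\c t found non-classical solutions, first for general operators [NV1] and then for Hessian ones [NV2]. With Tkachev they reached dimension five by means of the Cartan cubic $P_5$ [NTV]. In [NV3] they showed that $P_5(x)/|x|^{1+\delta}$, $0\le\delta<1$, solves a smooth Hessian equation. More recently Chu constructed solutions with large singular sets [Ch1], and solutions attached to all simple Euclidean Jordan algebras of rank at least three [Ch3]. His operators are not required to be Hessian, and for one of these solutions they cannot be.

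These results leave open how much regularity the invariance (1.3) provides. We answer this at two extremes. Equations which involve only a linear and a quadratic invariant are always regular. Hessian equations in many variables, on the other hand, reproduce every equation (1.1) on bounded sets of matrices.

\bigskip
{\bf Theorem 1.1.}

{\it Let $T:S^2(\R^n)\to\R^m$ be a linear map with $TI=0$. Suppose that $F$ satisfies $(1.2)$ and that $F(M)$ depends only on $\tr M$ and $|TM|$. Then every viscosity solution of $(1.1)$ in $B_1$ is classical, and
$$\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+|F(0)|\big),$$
where $\alpha>0$ and $C$ depend only on $n$, $T$ and $C_0$.}

\bigskip
The dependence on the two quantities is arbitrary: no convexity, differentiability or smallness is assumed. The first consequence is a complex form of Nirenberg's theorem for Hessian equations.

\bigskip
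{\bf Corollary 1.2.}

{\it Let $f$ be any Lipschitz function on $\R^2$ whose partial derivatives lie between two positive constants. Then all viscosity solutions of
$$f\big(\lambda(u_{i\bar j})\big)=0$$
in a domain of $\C^2$ belong to $C^{2,\alpha}_{\rm loc}$.}

\bigskip
Nirenberg's proof applies a $C^{1,\alpha}$ estimate for linear equations to the derivatives of $u$. No such estimate holds in $\C^2$. For $1/2<b<1$ put $v=(|z_1|^2-|z_2|^2)/|z|^{2b}$. On the unit sphere,
$$\det(v_{i\bar j})=-(1-b)^2(1+bv^2)<0 .$$
So $v$ solves a uniformly elliptic equation $a^{i\bar j}v_{i\bar j}=0$ off the origin, and yet it is not Lipschitz. Some restriction on the dimension is also needed in Corollary 1.2: the solutions of [NV3], regarded as functions of ${\rm Re}\,z$, are singular solutions of complex Hessian equations in $\C^5$.

In the real case, let $\sigma_k$ denote the elementary symmetric functions of the eigenvalues.

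\bigskip
{\bf Corollary 1.3.}

{\it In every dimension, the viscosity solutions of a uniformly elliptic equation
$$f\big(\sigma_1(D^2u),\sigma_2(D^2u)\big)=0$$
belong to $C^{2,\alpha}_{\rm loc}$. An entire solution with $|u|\le C(1+|x|^2)$ is a polynomial of degree at most two.}

\bigskip
Thus a Hessian equation with a non-classical solution must involve an invariant of degree at least three. The second theorem shows what happens when all invariants are allowed.

\bigskip
{\bf Theorem 1.4.}

{\it For each $n$ and $C_0$ there is $N\ge n$ with the following property. Let $F$ satisfy $(1.2)$ and let $R>0$. Then there are a quadratic form $Q$ on $\R^N=\R^n\times\R^{N-n}$ and a uniformly elliptic Hessian operator $H$ on $S^2(\R^N)$ such that
$$H\big((M\oplus0)+D^2Q\big)=F(M)\quad\hbox{for } \|M\|\le R.$$
If $F$ is smooth, so is $H$. In particular, a function $u\in C^{1,1}$ with $\|D^2u\|\le R$ solves $(1.1)$ if and only if $U(x,y)=u(x)+Q(x,y)$ solves $H(D^2U)=0$.}

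\bigskip
So every $C^{1,1}$ counterexample, including those of [Ch3], gives a counterexample for a Hessian equation. As an application we obtain large singular sets. The {\it singular set} of a function is the complement of the largest open set on which it is $C^2$.

\bigskip
{\bf Corollary 1.5.}

{\it There is a dimension $N$ in which some uniformly elliptic Hessian equation has a $C^{1,1}$ viscosity solution whose singular set has positive Lebesgue measure.}

\bigskip
Hence the $C^1$ hypothesis on the operator in the partial regularity theorem of [ASS] cannot be dropped, even for Hessian equations.

We do not decide whether general Hessian equations have singular solutions in real dimensions three and four, the cases left open by [NV3]. Theorem 1.4 raises the dimension, and it says nothing about solutions with unbounded Hessian.

Several ideas below are borrowed. We start from the $L^2$ method of Cordes [Cor]. The argument by a subsolution and two alternatives comes from the work of Uhlenbeck [U] and Giaquinta and Modica [GM] on variational systems. Our observation is that $TD^2u$ solves a non-variational system to which this scheme applies, with no second derivative of the nonlinearity entering. Theorem 1.4 uses the representation of an operator by finitely many directional derivatives [MW], [KT], and an extension formula like the one in [NV3].

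Section 2 collects the auxiliary facts. The theorems and their corollaries are proved in Section 3.

\section{Preliminary results}

Theorem 1.1 is clear if $T=0$, so we rescale $T$ to have
$$\max_{|\xi|=1}|T(\xi\otimes\xi)|=1.\leqno(2.1)$$
Write $(TM)^k=\tr(A^kM)$ with symmetric matrices $A^k$, and put $A(y)=\sum_k y_kA^k$ for $y\in\R^m$. Since $A(y)\xi\cdot\xi=y\cdot T(\xi\otimes\xi)$, we have
$$\|A(y)\|\le|y|,\qquad |TP|\le\tr P\quad\hbox{for }P\ge0.\leqno(2.2)$$
Until Lemma 2.5, constants depend only on $n$, $T$, $C_0$ and the radii or cutoffs involved.

\bigskip\noindent{\bf Lemma 2.1.} {\it Under the hypotheses of Theorem 1.1, equation $(1.1)$ has the same viscosity solutions as
$$\Delta u=g(|TD^2u|),\leqno(2.3)$$
where $|g(0)|\le nC_0|F(0)|$ and $g$ has Lipschitz constant at most $\kappa:=1-n/C_0^2<1$.}

\medskip
{\it Proof.} The function $t\mapsto F(M+tI)$ is an increasing bijection of $\R$, and $T(M+tI)=TM$. Hence there is a unique $g$ for which $F(M)$ has the sign of $\tr M-g(|TM|)$. The bound on $g(0)$ follows from $F(g(0)I/n)=0$.

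Take $P=\xi\otimes\xi$ with $|\xi|=|TP|=1$. Let $0\le\rho<\rho'$ and $d=\rho'-\rho$. For either sign, choose zeros of $F$ of the form
$$M=\pm\rho P+tI,\qquad M'=\pm\rho'P+t'I .$$
Then $M'-M=\pm(dP-sI)$ for some $s$. Thus $M+dP=M'+sI$ or $M'+dP=M+sI$. In both cases (1.2) gives $s\ge d/C_0^2$. Taking traces,
$$\pm\big(g(\rho')-g(\rho)\big)=d-ns\le\kappa d.\qquad\Box$$

\medskip
By (2.2), equation (2.3) is uniformly elliptic for every $\kappa$-Lipschitz $g$. This applies in particular to the truncations $g_k(\rho)=g(\min(\rho,k))$, $k\ge1$. Let $u$ solve (2.3) in $B_1$, and fix a slightly smaller ball. Denote by $u_k$ the solution for $g_k$ in that ball which has the boundary values of $u$. By stability and uniqueness of viscosity solutions, $u_k\to u$ uniformly.

\bigskip\noindent{\bf Lemma 2.2.} {\it A viscosity solution of $(2.3)$ in $B_1$ satisfies
$$\|u\|_{H^3(B_r)}\le C\big(\|u\|_{L^\infty(B_1)}+|g(0)|\big),\qquad r<1,$$
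and $u_k\to u$ in $H^2_{\rm loc}$. The map $V=TD^2u\in H^1_{\rm loc}$ is a weak solution of
$$\Delta V=TD^2\big(g(|V|)\big),\leqno(2.4)$$
that is,
$$\sum_k\int\nabla V^k\cdot\nabla\varphi^k=\sum_k\int A^k\nabla g(|V|)\cdot\nabla\varphi^k$$
for all compactly supported $\varphi\in H^1$.}

\medskip
{\it Proof.} Suppose that $w\in H^2_{\rm loc}$ and $|\Delta w|\le\kappa|TD^2w|+b$ almost everywhere, with $b$ a constant. Let $\eta$ be a smooth cutoff. Plancherel's theorem and (2.1) give
$$\|TD^2(\eta w)\|_{L^2}\le\|\Delta(\eta w)\|_{L^2}=\|D^2(\eta w)\|_{L^2}.$$
The product rule gives
$$\|\Delta(\eta w)\|_{L^2}\le\kappa\|TD^2(\eta w)\|_{L^2}+C\big(\|w\|_{H^1({\rm supp}\,\eta)}+b\big).$$
As $\kappa<1$, it follows that
$$\|D^2(\eta w)\|_{L^2}\le C\big(\|w\|_{H^1({\rm supp}\,\eta)}+b\big).\leqno(2.5)$$

Since $g_k$ is bounded, $\Delta u_k$ is bounded. So $u_k\in W^{2,q}_{\rm loc}$ for all finite $q$, and $u_k$ satisfies its equation almost everywhere. Its gradient is bounded locally, uniformly in $k$, by the interior $C^{1,\epsilon}$ estimate [CC, Corollary 5.7].

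Apply (2.5) to $u_k$ with $b=|g(0)|$, and then to its difference quotients with $b=0$. This bounds $u_k$ in $H^3_{\rm loc}$, uniformly in $k$. Hence $u_k\to u$ in $H^2_{\rm loc}$, the stated estimate holds, and $u$ satisfies (2.3) almost everywhere. Applying $TD^2$ to (2.3) gives (2.4). $\Box$

\medskip
From now on a {\it solution of} (2.4) means an $H^1_{\rm loc}$ weak solution for some $\kappa$-Lipschitz $g$. This class is preserved by translations, by dilations and by multiplication of $V$ by positive constants. Adding a constant to $g$ does not change (2.4).

\bigskip\noindent{\bf Lemma 2.3.} {\it If $V$ solves $(2.4)$ in $B_1$ and $c\in\R^m$, then for $r<1$}
$$\|\nabla V\|_{L^2(B_r)}\le C\|V-c\|_{L^2(B_1)}.$$

{\it Proof.} Take a cutoff $\eta$ in $B_1$ equal to $1$ on $B_r$. Put
$$W=\eta(V-c),\qquad \sigma=\eta\big(g(|V|)-g(|c|)\big),\qquad E=\|V-c\|_{L^2(B_1)}.$$
Then $\|\nabla\sigma\|_{L^2}\le\kappa\|\nabla W\|_{L^2}+CE$. Testing (2.4) with $\eta W$ gives
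$$\|\nabla W\|_{L^2}^2\le\sum_k\int A^k\nabla\sigma\cdot\nabla W^k+CE\big(\|\nabla W\|_{L^2}+E\big).$$
By Plancherel's theorem and (2.1), the sum is at most $\|\nabla\sigma\|_{L^2}\|\nabla W\|_{L^2}$. The claim follows because $\kappa<1$. $\Box$

\medskip
We also recall the estimates of De Giorgi and Moser [HL, Chapter 4].

\bigskip\noindent{\bf Lemma 2.4.} {\it Let $a(x)$ be measurable and symmetric, with $(1-\kappa)I\le a\le2I$, and let $w\in H^1_{\rm loc}(B_1)$.

\smallskip
{\rm(a)} If $w\ge0$ and $\dv(a\nabla w)\ge0$, then $\sup_{B_r}w\le C_q\|w\|_{L^q(B_{r'})}$ for all $r<r'<1$ and $q>0$.

\smallskip
{\rm(b)} If $w\ge0$ and $\dv(a\nabla w)\le0$, then $\int_{B_{3/4}}w\le C\inf_{B_{1/4}}w$.

\smallskip
{\rm(c)} If $\dv(a\nabla w)=0$, then $\|w\|_{C^{\alpha_0}(B_{3/4})}\le C\|w\|_{L^2(B_1)}$, where $\alpha_0\in(0,1)$ depends only on $n$ and $\kappa$.}

\bigskip
The last lemma prepares the proof of Theorem 1.4. It is a form of the representation in [MW], [KT].

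\bigskip\noindent{\bf Lemma 2.5.} {\it Given $n$ and $C_0$, there are $0<c_1<c_2$ and vectors $v_1,\dots,v_N\in\R^n$ with $\sum v_j\otimes v_j=I$ such that:

\smallskip
{\rm(a)} the map $L:S^2(\R^n)\to\R^N$, $(LM)_j=Mv_j\cdot v_j$, is injective;

\smallskip
{\rm(b)} for each $F$ satisfying $(1.2)$ and each $R>0$, there is a Lipschitz function $f_0$ on $\R^N$ with $c_1\le\partial_jf_0\le c_2$ and $f_0(LM)=F(M)$ for $\|M\|\le R$;

\smallskip
{\rm(c)} if $F$ is smooth, $f_0$ can be chosen smooth.}

\medskip
{\it Proof.} Put $\ell=1/(2nC_0)$. Cover the compact set $\{\ell I\le a\le C_0I\}$ by finitely many simplices with positive definite vertices. Choose an orthonormal eigenbasis of each vertex, say $k$ bases in all. Let $v_1,\dots,v_N$ be all these vectors divided by $\sqrt k$, so that $N=kn$ and $\sum v_j\otimes v_j=I$.

Every matrix in the compact set is a non-negative combination of the $v_j\otimes v_j$. These therefore span $S^2(\R^n)$, which proves (a). If $2\ell I\le a\le C_0I$, we apply this to $a-\ell I$ and obtain
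$$a=\sum t_j\,v_j\otimes v_j,\qquad \ell\le t_j\le NC_0 .$$
The upper bound follows by taking the trace.

By (1.2), $F(M)-F(M')\le\tr a(M-M')$ for some such $a$. Hence
$$F(M)-F(M')\le\Theta(LM-LM'),\qquad \Theta(y):=\sum_j\big(NC_0\,y_j^+-\ell\,y_j^-\big).$$
Define
$$f_*(y)=\inf_{M'}\{F(M')+\Theta(y-LM')\}.$$
The function $\Theta$ is subadditive, so $f_*$ is finite. Moreover $f_*\circ L=F$ and $\ell\le\partial_jf_*\le NC_0$. This proves (b), with $c_1=\ell/2$ and $c_2=2NC_0$.

Now let $F$ be smooth. Let $Y$ be the range of $L$, and let $L^+$ be the inverse of $L$ on $Y$, extended by zero on $Y^\perp$. Mollify $f_*$ at scale $\epsilon$ along $Y$ and at scale $\epsilon^2$ along $Y^\perp$, and call the result $f_\epsilon$. It is smooth and has the same bounds on its partial derivatives.

The mollification along $Y^\perp$ changes $f_*$ by $O(\epsilon^2)$. It therefore changes the derivatives along $Y$ of the other mollification by $O(\epsilon)$. So $f_\epsilon\circ L\to F$ in $C^1_{\rm loc}$. Let $\chi$ be a cutoff equal to $1$ for $\|M\|\le R$. For small $\epsilon$ the function
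$$f_0=f_\epsilon+\big(\chi\cdot(F-f_\epsilon\circ L)\big)\circ L^+$$
has all the required properties. $\Box$

\section{Proofs}

By Schauder's estimates, Theorem 1.1 reduces to the H\"older continuity of $V=TD^2u$. We first show that a power of $\rho=|V|$ is a subsolution of a linear equation.

On the set $\{\rho>0\}$ put $e=V/\rho$. Let $\gamma=g'(\rho)$ wherever this derivative exists, and $\gamma=0$ elsewhere. Then $\nabla g(\rho)=\gamma\nabla\rho$ almost everywhere. Put
$$a=I-\gamma A(e)\quad\hbox{on }\{\rho>0\},\qquad a=I\quad\hbox{on }\{\rho=0\}.$$
By (2.2), $(1-\kappa)I\le a\le2I$.

\bigskip\noindent{\bf Lemma 3.1.} {\it Let $V$ solve $(2.4)$.

\smallskip
{\rm(a)} If $g$ is constant on $[k,\infty)$ for some $k>0$, then $V$ is locally bounded.

\smallskip
{\rm(b)} If $V$ is locally bounded, then $\dv(a\nabla\rho^p)\ge0$ for $p=2+\frac{n}{4(1-\kappa)}$.}

\medskip
{\it Proof.} Let $\zeta=h(\rho)\psi$, where $0\le\psi\in C_0^\infty$ and the function $h\ge0$ is specified below. We test (2.4) with $\zeta e$. On $\{\rho>0\}$ we have $\partial_jV=e\,\partial_j\rho+\rho\,\partial_je$ and $e\cdot\partial_je=0$. Therefore
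$$\int a\nabla\rho\cdot\nabla\zeta+\int\zeta\rho|\nabla e|^2=\int\zeta\gamma\sum_j\big(A(\partial_je)\nabla\rho\big)_j .$$
By (2.2), the last integrand is at most
$$\zeta|\gamma|\sqrt n\,|\nabla e|\,|\nabla\rho|\le\zeta\rho|\nabla e|^2+\frac n4\,\zeta\gamma^2\,\frac{|\nabla\rho|^2}{\rho}.$$
Hence
$$\int a\nabla\rho\cdot\nabla\zeta\le\frac n4\int\zeta\gamma^2\,\frac{|\nabla\rho|^2}{\rho}.\leqno(3.1)$$

For (a), take $h(\rho)=\min\{1,(\rho-k)^+/\epsilon\}$. The map $V\mapsto h(|V|)V/|V|$ is Lipschitz, so the test function is admissible. On $\{\rho>k\}$ we have $\gamma=0$ and $a=I$. Since $h'\ge0$, (3.1) gives $\int h(\rho)\nabla\rho\cdot\nabla\psi\le0$. Letting $\epsilon\to0$, we find that $(\rho-k)^+$ is subharmonic, hence locally bounded.

For (b), take $h(\rho)=p\rho^{p-1}$. This is admissible because $V\mapsto|V|^{p-2}V$ is $C^1$ and $V$ is locally bounded. Now (3.1) gives
$$\int a\nabla\rho^p\cdot\nabla\psi\le p\Big(\frac n4-(p-1)(1-\kappa)\Big)\int\psi\,\rho^{p-2}|\nabla\rho|^2\le0.\qquad\Box$$

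\bigskip\noindent{\bf Corollary 3.1.} {\it A viscosity solution of $(2.3)$ in $B_1$ satisfies}
$$\sup_{B_{7/8}}|TD^2u|\le C\big(\|u\|_{L^\infty(B_1)}+|g(0)|\big).$$

{\it Proof.} Both parts of Lemma 3.1 apply to $V_k=TD^2u_k$. Lemma 2.4(a), with $w=|V_k|^p$ and $q=2/p$, gives
$$\sup_{B_{7/8}}|V_k|\le C\|V_k\|_{L^2(B_{9/10})}.$$
Let $k\to\infty$ and use Lemma 2.2. $\Box$

\medskip
Fix a center for the balls $B_r$. Denote by $V_r$ the mean of $V$ over $B_r$, and put
$$\Phi(r)=\Big(\frac1{|B_r|}\int_{B_r}|V-V_r|^2\Big)^{1/2},\qquad \mu(r)=\sup_{B_r}|V| .$$
The next lemma treats the case where $V$ is close to a non-zero constant.

\bigskip\noindent{\bf Lemma 3.2.} {\it There are $\theta\in(0,1/4)$ and $\delta>0$ with the following property. If $V$ solves $(2.4)$ in $B_r$ and $\Phi(r)\le\delta|V_r|$, then $\Phi(\theta^ir)\le2^{-i}\Phi(r)$ for all $i\ge1$.}

\medskip
{\it Proof.} We begin with the limiting system
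$$\Delta W=TD^2\big(h(e\cdot W)\big)\quad\hbox{in }B_1.\leqno(3.2)$$
Here $e$ is a constant unit vector, $h$ is $\kappa$-Lipschitz with $h(0)=0$, and $W\in H^1_{\rm loc}$ satisfies $\int_{B_1}|W|^2\le|B_1|$.

Take the scalar product of (3.2) with $e$. The function $s=e\cdot W$ then satisfies
$$\dv\big((I-h'(s)A(e))\nabla s\big)=0.$$
By Lemma 2.4(c), $h(s)$ is bounded in $C^{\alpha_0}(B_{3/4})$. So there is $\phi$, bounded in $C^{2,\alpha_0}(B_{2/3})$, with $\Delta\phi=h(s)$. The map $W-TD^2\phi$ is harmonic and bounded in $L^2(B_{2/3})$. It follows that
$$|W(x)-W(0)|\le C_1|x|^{\alpha_0}\quad\hbox{in }B_{1/2}.$$
Fix $\theta<1/4$ with $C_1\theta^{\alpha_0}<1/2$.

We claim that, for small $\delta$, the hypothesis implies $\Phi(\theta r)\le\Phi(r)/2$. We may take $r=1$. If the claim fails, there are solutions $V^{(j)}$, with nonlinearities $g^{(j)}$, which violate the conclusion. Their means $c_j$ over $B_1$ and their excesses $\epsilon_j=\Phi(1)>0$ satisfy $\epsilon_j/|c_j|\to0$.

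Extend $g^{(j)}$ by a constant to negative arguments, and put
$$W_j=\frac{V^{(j)}-c_j}{\epsilon_j},\qquad s_j=\frac{|c_j+\epsilon_jW_j|-|c_j|}{\epsilon_j},$$
$$h_j(s)=\frac{g^{(j)}(|c_j|+\epsilon_js)-g^{(j)}(|c_j|)}{\epsilon_j}.$$
Then $\Delta W_j=TD^2(h_j(s_j))$, and $|h_j(s_j)|\le|s_j|\le|W_j|$.

By Lemma 2.3, the $W_j$ are bounded in $H^1_{\rm loc}(B_1)$. Along a subsequence, $W_j\to W$ in $L^2_{\rm loc}$ and almost everywhere, $c_j/|c_j|\to e$, and $h_j\to h$ locally uniformly. Since $\epsilon_j/|c_j|\to0$, we have $s_j\to e\cdot W$ almost everywhere. Hence $h_j(s_j)\to h(e\cdot W)$ in $L^2_{\rm loc}$, and $W$ solves (3.2).

The excess of $W$ on $B_\theta$ is thus at most $C_1\theta^{\alpha_0}<1/2$. The excess of each $W_j$ on $B_\theta$ is greater than $1/2$. This contradiction proves the claim.

Finally, decrease $\delta$ so that $\theta^{-n/2}\delta\le1/2$. Then
$$|V_{\theta r}-V_r|\le\theta^{-n/2}\Phi(r)\le|V_r|/2 .$$
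So $\Phi(\theta r)\le\delta|V_r|/2\le\delta|V_{\theta r}|$. The hypothesis holds again at the radius $\theta r$, and the claim can be iterated. $\Box$

\bigskip\noindent{\bf Lemma 3.3.} {\it There is $\epsilon\in(0,1/2)$ such that every bounded solution of $(2.4)$ in $B_r$ satisfies
$$\mu(r/4)\le(1-\epsilon)\mu(r)\qquad\hbox{or}\qquad \Phi(r/4)\le\delta|V_{r/4}|,$$
with $\delta$ as in Lemma 3.2.}

\medskip
{\it Proof.} Suppose not. After rescaling, there are solutions $V^{(j)}$ in $B_1$ with $\mu(1)=1$ and $\mu(1/4)\to1$, for all of which the second inequality fails. Normalize $g^{(j)}(1)=0$.

By Lemma 3.1(b), $1-|V^{(j)}|^p$ is a non-negative supersolution. Its infimum over $B_{1/4}$ tends to $0$. By Lemma 2.4(b), $|V^{(j)}|\to1$ in $L^1(B_{3/4})$, and hence in $L^2(B_{3/4})$. Consequently $g^{(j)}(|V^{(j)}|)\to0$ in $L^2(B_{3/4})$.

By Lemma 2.3, a subsequence of $V^{(j)}$ converges in $L^2(B_{3/4})$ to a map $V$. This map is harmonic by (2.4), and $|V|=1$. Thus $2|\nabla V|^2=\Delta|V|^2=0$, so $V$ is a constant unit vector. The second inequality therefore holds for large $j$, a contradiction. $\Box$

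\bigskip\noindent{\bf Proposition 3.1.} {\it There is $\alpha\in(0,1)$ such that every bounded solution of $(2.4)$ in $B_{r_0}$ satisfies}
$$\Phi(r)\le C(r/r_0)^\alpha\mu(r_0),\qquad 0<r\le r_0 .$$

{\it Proof.} Choose $\alpha>0$ with $4^{-\alpha}\ge1-\epsilon$ and $\theta^\alpha\ge1/2$. Put $r_j=4^{-j}r_0$. Let $J\le\infty$ be the first index for which $\mu(r_{J+1})>(1-\epsilon)\mu(r_J)$. For $r_{j+1}\le r\le r_j$ with $j\le J$,
$$\Phi(r)\le\mu(r_j)\le(1-\epsilon)^j\mu(r_0)\le(4r/r_0)^\alpha\mu(r_0).$$
This finishes the proof if $J=\infty$.

If $J$ is finite, Lemma 3.3 shows that Lemma 3.2 applies at the radius $r_{J+1}$. For $\theta^{i+1}r_{J+1}\le r\le\theta^ir_{J+1}$ we then have
$$\Phi(r)\le\theta^{-n/2}2^{-i}\Phi(r_{J+1})\le C(r/r_{J+1})^\alpha\Phi(r_{J+1}).$$
Combining this with the first estimate at $r_{J+1}$ proves the proposition. $\Box$

\bigskip
{\it Proof of Theorem 1.1.} By Lemmas 2.1 and 2.2 and Corollary 3.1, $V=TD^2u$ solves (2.4) and satisfies
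$$\sup_{B_{7/8}}|V|\le C\big(\|u\|_{L^\infty(B_1)}+|F(0)|\big).$$
Apply Proposition 3.1 with $r_0=1/8$ at every point of $B_{3/4}$. Campanato's criterion bounds $V$ in $C^\alpha(B_{2/3})$. Hence $\Delta u=g(|V|)$ is bounded in $C^\alpha(B_{2/3})$, and Schauder's estimate gives the stated inequality. Translating and rescaling shows that $u$ is classical in all of $B_1$. $\Box$

\bigskip
{\it Proof of Corollary 1.2.} Define $T:S^2(\R^4)\to\R^3$ by
$$TD^2u=4\big(u_{1\bar1}-u_{2\bar2},\ 2\,{\rm Re}\,u_{1\bar2},\ 2\,{\rm Im}\,u_{1\bar2}\big).$$
Then $TI=0$, and the eigenvalues of $(u_{i\bar j})$ are $\frac18(\Delta u\pm|TD^2u|)$. Adding a real matrix $P\ge0$ to $D^2u$ adds to $(u_{i\bar j})$ a non-negative Hermitian matrix of trace $\frac14\tr P$. So neither eigenvalue decreases, and their sum increases by $\frac14\tr P$. The equation therefore satisfies (1.2), and Theorem 1.1 applies. $\Box$

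\bigskip
{\it Proof of Corollary 1.3.} Take $TM=M-\frac1n(\tr M)I$. Then
$$\sigma_1=\tr M,\qquad 2\sigma_2=\frac{n-1}{n}(\tr M)^2-|TM|^2,$$
so Theorem 1.1 applies. If $u$ is entire and has quadratic growth, apply the theorem to $u(Rx)/R^2$. This gives $[D^2u]_{C^\alpha(B_{R/2})}\le CR^{-\alpha}$. Letting $R\to\infty$ shows that $D^2u$ is constant. $\Box$

\bigskip
{\it Proof of Theorem 1.4.} Take $v_j$, $L$ and $f_0$ from Lemma 2.5, and let $L^+$ be the left inverse of $L$ used in its proof. Let $\pi:\R^N\to\R^n$ send the $j$-th coordinate vector to $v_j$. Then $\pi\,{}^t\pi=I$. So, in suitable orthonormal coordinates, $\pi$ is the projection onto the first factor of $\R^n\times\R^{N-n}$ and ${}^t\pi M\pi=M\oplus0$.

Put $d=(1,2,\dots,N)$ and $D={\rm diag}\,d$. Since $D$ has simple spectrum, the map
$$\psi(M)=\lambda(D+{}^t\pi M\pi)-d$$
is analytic near $M=0$, and $\psi(0)=0$. Its differential at $0$ is given by the diagonal entries of ${}^t\pi M\pi$, so it equals $L$. Consequently
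$$\Psi_K(M):=\lambda(KD+{}^t\pi M\pi)-Kd=K\psi(M/K)$$
converges to $LM$ in $C^1$ on bounded sets as $K\to\infty$.

Fix a cutoff $\chi$ equal to $1$ for $\|M\|\le R$, and put
$$\Upsilon(y)=y+\big(\chi\cdot(\Psi_K-L)\big)(L^+y),\qquad y\in\R^N .$$
As $K\to\infty$, the differential of $\Upsilon$ tends uniformly to the identity. So for large $K$, $\Upsilon$ is a smooth diffeomorphism of $\R^N$, and $f=f_0\circ\Upsilon^{-1}$ satisfies $c_1/2\le\partial_jf\le2c_2$. For $\|M\|\le R$ we have $\Upsilon(LM)=\Psi_K(M)$, and therefore $f(\Psi_K(M))=F(M)$.

Fix such a $K$, large enough that all the matrices $KD+{}^t\pi M\pi$ with $\|M\|\le R$ have simple spectrum. Let $Q$ be the quadratic form with $D^2Q=KD$, and define
$$H(S)=f\big(\lambda(S)-Kd\big).$$
This is a Hessian operator, and it satisfies the identity of the theorem. If $P\ge0$, each eigenvalue of $S+P$ is at least the corresponding eigenvalue of $S$, and the increments add up to $\tr P$. Hence
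$$\frac{c_1}2\tr P\le H(S+P)-H(S)\le2c_2\tr P .$$

Suppose now that $F$ is smooth, and take $f_0$ smooth. Then $H$ is smooth on the open set $\mathcal U$ of matrices with simple spectrum. The orthogonal conjugates of the matrices $KD+{}^t\pi M\pi$, $\|M\|\le R$, form a compact subset of $\mathcal U$. Choose an $O(N)$-invariant function $\beta\in C_0^\infty(\mathcal U)$, $0\le\beta\le1$, equal to $1$ on this set.

Let $H_\epsilon$ be the mollification of $H$ by a radial kernel on $S^2(\R^N)$. It is $O(N)$-invariant and has the same ellipticity bounds as $H$. The operator $\beta H+(1-\beta)H_\epsilon$ is smooth and invariant, and it still satisfies the identity. Its differential is
$$\beta\,DH+(1-\beta)\,DH_\epsilon+(H-H_\epsilon)\,D\beta ,$$
and the last term tends to zero uniformly. So this operator is uniformly elliptic for small $\epsilon$, and we take it as the new $H$.

Finally, let $u\in C^{1,1}$ with $\|D^2u\|\le R$. Then $H(D^2U(x,y))=F(D^2u(x))$ almost everywhere. A $C^{1,1}$ function is a viscosity solution exactly when it satisfies the equation almost everywhere [CCKS]. This proves the last assertion. $\Box$

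\bigskip
{\it Proof of Corollary 1.5.} We use [Ch1, Theorem 1.4 and its preceding discussion are not needed; we use only the first main theorem], which states the following. For every non-empty compact nowhere dense set $Z$ in the unit ball of $\R^5$, there are a uniformly elliptic $F$ and a viscosity solution $u\in C^{1,1}(B_1)$ of (1.1) whose singular set is the union of $Z$ and a countable set.

Choose $Z$ of positive measure, and apply Theorem 1.4 with $R=\sup\|D^2u\|$. The function $U=u+Q$ solves a uniformly elliptic Hessian equation in $B_1\times\R^{N-5}$. Its singular set contains $Z\times\R^{N-5}$. $\Box$

\bigskip
\centerline{REFERENCES}

\medskip\noindent [ASS] S. Armstrong, L. Silvestre, C. Smart, {\it Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\medskip\noindent [CaC] X. Cabr\'e, L. Caffarelli, {\it Interior $C^{2,\alpha}$ regularity theory for a class of nonconvex fully nonlinear elliptic equations}, J. Math. Pures Appl. 82 (2003), 573--612.

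\medskip\noindent [CC] L. Caffarelli, X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., Providence, R.I., 1995.

\medskip\noindent [CCKS] L. Caffarelli, M. Crandall, M. Kocan, A. \'Swi\c ech, {\it On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. 49 (1996), 365--397.

\medskip\noindent [Ch1] B. Chu, {\it On singular sets of fully nonlinear uniformly elliptic equations}, arXiv:2608.18217.

\medskip\noindent [Ch2] B. Chu, {\it Nirenberg's theorem and singular solutions from traceless symmetric matrices}, arXiv:2609.25416.

\medskip\noindent [Ch3] B. Chu, {\it Singular solutions from simple Euclidean Jordan algebras}, arXiv:2611.04378.

\medskip\noindent [CIL] M. Crandall, H. Ishii, P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

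\medskip\noindent [Col] T. Collins, {\it $C^{2,\alpha}$ estimates for nonlinear elliptic equations of twisted type}, Calc. Var. Partial Differential Equations 55 (2016).

\medskip\noindent [Cor] H. O. Cordes, {\it Zero order a priori estimates for solutions of elliptic differential equations}, Proc. Sympos. Pure Math. 4 (1961), 157--166.

\medskip\noindent [CY] L. Caffarelli, Y. Yuan, {\it A priori estimates for solutions of fully nonlinear equations with convex level set}, Indiana Univ. Math. J. 49 (2000), 681--695.

\medskip\noindent [E] L. C. Evans, {\it Classical solutions of fully nonlinear, convex, second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982), 333--363.

\medskip\noindent [GM] M. Giaquinta, G. Modica, {\it Remarks on the regularity of the minimizers of certain degenerate functionals}, Manuscripta Math. 57 (1986), 55--99.

\medskip\noindent [HL] Q. Han, F. Lin, {\it Elliptic Partial Differential Equations}, 2nd ed., Courant Lecture Notes 1, Amer. Math. Soc., 2011.

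\medskip\noindent [K] N. V. Krylov, {\it Boundedly inhomogeneous elliptic and parabolic equations}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 487--523.

\medskip\noindent [KT] H.-J. Kuo, N. Trudinger, {\it Discrete methods for fully nonlinear elliptic equations}, SIAM J. Numer. Anal. 29 (1992), 123--135.

\medskip\noindent [MW] T. Motzkin, W. Wasow, {\it On the approximation of linear elliptic differential equations by difference equations with positive coefficients}, J. Math. Physics 31 (1953), 253--259.

\medskip\noindent [N] L. Nirenberg, {\it On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.

\medskip\noindent [NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t, {\it A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\medskip\noindent [NV1] N. Nadirashvili, S. Vl\u adu\c t, {\it Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

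\medskip\noindent [NV2] N. Nadirashvili, S. Vl\u adu\c t, {\it Singular solutions of Hessian fully nonlinear elliptic equations}, Adv. Math. 228 (2011), 1718--1741.

\medskip\noindent [NV3] N. Nadirashvili, S. Vl\u adu\c t, {\it Singular solutions of Hessian elliptic equations in five dimensions}, J. Math. Pures Appl. 100 (2013), 769--784.

\medskip\noindent [U] K. Uhlenbeck, {\it Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977), 219--240.

\medskip\noindent [Y] Y. Yuan, {\it A priori estimates for solutions of fully nonlinear special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001), 261--270.

\end{document}
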